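\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\E}{\mathbb{E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\pl}{\partial}
\newcommand{\ka}{\kappa}
\newcommand{\lb}{\lambda}
\newcommand{\ep}{\varepsilon}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\title{The correlation functions of the Sine$_\beta$ process\\ for rational $\beta$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We compute all correlation functions of the Sine$_\beta$ process, the bulk
limit of Dyson's log-gas, for every rational $\beta=2p/q$. The $n$-point
function is the boundary value of an explicit contour integral of dimension
$n(p+q-1)$. The problem is reduced to a duality for ratios of characteristic
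polynomials of the circular ensemble. This duality holds for all $\beta>0$,
and is proved by solving the Virasoro constraints.

We also show that, for rational $\beta$, the correlation functions of
Sine$_\beta$ and Airy$_\beta$ satisfy linear differential equations with
polynomial coefficients, and we establish the form of the large distance
expansion of the $n$-point functions in the bulk.
\end{abstract}

\tableofcontents

\section{Main result}

Dyson's circular ensemble consists of $N$ points $\lb_i=e^{i\theta_i}$,
$|\theta_i|\le\pi$, with law
\begin{equation}\label{circ}
\frac1{Z_N}\prod_{i<j}|\lb_i-\lb_j|^{\beta}\prod_1^N\frac{d\theta_i}{2\pi},
\qquad Z_N=\frac{\Gamma(1+\ka N)}{\Gamma(1+\ka)^N},\qquad \ka:=\frac\beta2>0 .
\end{equation}
As $N\to\infty$, the points $N\theta_i$ converge in law to the
{\bf Sine$_\beta$ process}, which is stationary with density $1/2\pi$
\cite{KS,Na}. The Gaussian ensemble has density proportional to
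\begin{equation}\label{gauss}
\prod_{i<j}|\lb_i-\lb_j|^{\beta}\prod_1^Ne^{-\ka\lb_i^2/2},\qquad\lb\in\R^N .
\end{equation}
Here the points $2\sqrt N\lb_i$ converge to Sine$_\beta$ \cite{VV}, and the
points $N^{1/6}(\lb_i-2\sqrt N)$ converge to the {\bf Airy$_\beta$ point
process} \cite{RRV}. The correlation function $\rho_n(x_1,\dots,x_n)$ of a
point process is the density of its $n$-th factorial moment measure.

For Sine$_\beta$, the $\rho_n$ are determinants or Pfaffians when
$\beta=1,2,4$ \cite{Dy}, and Forrester \cite{Fo1,Fo2} found them for all
even $\beta$. For rational $\beta$, the function $\rho_2$ was obtained by Ha
\cite{Ha} and by Lesage, Pasquier and Serban \cite{LPS}. The question left
open is whether every $\rho_n$ is given by a finite-dimensional integral when
$\beta$ is rational. To our knowledge no such formula was available even for
$\beta=3$, $n=3$. This paper gives one for all $n$ and all
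$$
\beta=2\ka=\frac{2p}{q},\qquad p,q\ \mbox{coprime positive integers.}
$$

For $R,h>0$, let $\Gamma_+(R,h)$ be the path which comes down the line
$\Re\tau=-R$ from infinity to $-R+ih$, runs to $R+ih$, and goes up the line
$\Re\tau=R$. Let $\Gamma_-(R,h)$ be its complex conjugate. {\em In a multiple
integral over a path, the variables are always ordered along the path.} All
powers are principal values, taken factor by factor, and
$\Delta(\tau)^\gamma:=\prod_{a<b}(\tau_b-\tau_a)^\gamma$. For $\ep>0$ put
$$
f_\ep(s)=(\ep-is)^{\ka+p}(\ep+is)^{\ka-p},\qquad
h_\ep(s)=\frac{(\ep+is)^{q-1}}{(\ep-is)^{q+1}},
$$
$$
A=\frac{\Gamma(1+\ka)}{2\pi\ka^{\ka}},\qquad B=\frac{\Gamma(1/\ka)}{2\pi}.
$$
Given $x\in\R^n$, take $R>\max|x_j|$ and $\Gamma_\pm=\Gamma_\pm(R,\ep/2)$,
and define
\begin{align}
G_\ep(x):={}&(A^qB^pe^{p\ep})^n\,e^{i\ka\sum x_j}
\int_{\Gamma_-}d^{\,np}\sigma\int_{\Gamma_+}d^{\,n(q-1)}\tau\;
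\frac{\Delta(\sigma)^{2/\ka}\,\Delta(\tau)^{2\ka}}
{\prod_{l,a}\bigl(i(\sigma_l-\tau_a)\bigr)^2}\nonumber\\
&\times\prod_{l}\Bigl(e^{-i\sigma_l}\prod_{j=1}^nh_\ep(\sigma_l-x_j)\Bigr)
\prod_{a}\Bigl(e^{i\ka\tau_a}\prod_{j=1}^nf_\ep(\tau_a-x_j)\Bigr).
\label{G}
\end{align}
The integrand is continuous and decays exponentially along the paths.

\begin{theorem}\label{main}
For $\beta=2p/q$ and every $n\ge1$, the $n$-point function of Sine$_\beta$ is
\begin{equation}\label{formula}
\rho_n(x)=\prod_{i<j}|x_i-x_j|^\beta\;G_0(x),\qquad
G_0(x):=\lim_{\ep\searrow0}G_\ep(x).
\end{equation}
Moreover $|G_\ep(x)-G_0(x)|\le C\ep^{\eta}$ for $x\in\R^n$ and
$0<\ep\le\frac12$, where $\eta=\min(1,\beta)$ and $C=C(\beta,n)$.
\end{theorem}

\begin{theorem}\label{ode}
Let $\beta=2p/q$, and let $\rho_n$ belong to Sine$_\beta$ or to Airy$_\beta$.
For each $j$ there are polynomials $A_0,\dots,A_d$, not all zero, with
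$d\le4^{n(p+q-1)}$, such that
\begin{equation}
\sum_{r=0}^dA_r(x_1,\dots,x_n)\frac{\pl^r\rho_n}{\pl x_j^r}=0
\end{equation}
in the sense of distributions, on the set where the $x_i$ are distinct.
\end{theorem}

\begin{theorem}\label{asym}
Let $\beta=2p/q$ and $x_1<\dots<x_n$. As $L\to\infty$, the $n$-point function
of Sine$_\beta$ has an asymptotic expansion to all orders,
\begin{equation}\label{expansion}
\rho_n(Lx)\sim\sum_{m}
\frac{e^{iL\sum m_jx_j}}{L^{(2/\beta)\sum m_j^2}}
\sum_{r\ge0}\frac{c_{m,r}(x)}{L^r},
\end{equation}
where $m$ runs over the finitely many integer vectors with $\sum m_j=0$ and
all $m_j\le p$.
\end{theorem}

\noindent\underline{\it Remark:} For even $\beta$ there are no
$\tau$-variables, and one may put $\ep=0$ in (\ref{G}) after lifting
$\Gamma_-$ above the real axis. In general the two paths are pinched at the
$x_j$, and the limit is needed; see the appendix. The frequencies and
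exponents in (\ref{expansion}) are those predicted by Haldane's harmonic fluid
theory \cite{Hal}. We do not evaluate the $c_{m,r}$, and the bound on $d$ is
not sharp. Irrational $\beta$ is covered only by Theorem \ref{duality} below.

\medskip

The plan comes from the work of Adler and van Moerbeke on the Airy process
\cite{AvM}. They start from a differential equation for a joint distribution
at finite size, derived in \cite{AvM1} from Virasoro constraints and the Toda
lattice. The size enters it only as a parameter, so the scaling limit can be
taken on the equation, and boundary conditions then select the solution. We
use Virasoro constraints in the same way, but without a Toda lattice. They
suffice for averages of characteristic polynomials raised to the powers $1$
and $-\ka$. The power $\ka$, which the correlation functions require, is then
reached through the relation
\begin{equation}\label{key}
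\ka=p-(q-1)\ka .
\end{equation}

Integrals with two kinds of variables, as in (\ref{G}), are due to Dotsenko
and Fateev \cite{DF}, and our loops are of the kind used by Felder \cite{Fe}.
The case $K=0$ of Theorem \ref{duality} is the known duality of rectangular
Jack functions; see Mimachi and Yamada \cite{MY} and Matsumoto \cite{Mat}. The
system (\ref{bpz}) is of the type found by Kaneko \cite{Ka} and extended to
ratios by Desrosiers and Liu \cite{DL}. For even $\beta$, differential
equations for the density and the pair correlation are given by Rahman and
Forrester \cite{RF} and by Qu and Valk\'o \cite{QV}. For all $\beta>0$, the
paper \cite{QV} expresses $\rho_2$ through a diffusion, and Assiotis and
Najnudel \cite{AN} express $\rho_n$ through moments of a random entire
function. Those formulae are expectations over infinite-dimensional spaces,
and we do not use them.

\section{Ratios of characteristic polynomials}

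In this section $\ka>0$ is arbitrary and $\E_N$ refers to (\ref{circ}). Fix
integers $N,k\ge1$ and $0\le K\le N$, and set
$$
b=\ka(N-K)+k,\qquad
S_K(b;\ka)=\prod_{j=1}^K
\frac{\Gamma(b+\ka j)}{\Gamma(\ka)\,\Gamma(b+1+\ka(j-1))}.
$$
Let $y_c=e^{iw_c}$, $1\le c\le K$, where $|\Re w_c|<R<\pi$ and
$\Im w_c>h>0$. Let
$$
W(z)=\exp\sum_{r\ge1}t_rz^r ,
$$
the series being convergent near the closed unit disc. Write
$u_l=e^{i\sigma_l}$, $v_a=e^{i\tau_a}$ and
$D(\tau)^\gamma=\prod_{a<a'}\bigl(2\sin\frac{\tau_{a'}-\tau_a}2\bigr)^\gamma$.
We compare the $N$-fold integral
$$
I=\E_N\prod_{i=1}^N\Bigl(\lb_i^{-k}\,W(\lb_i)
\prod_{c=1}^K(1-y_c/\lb_i)^{-\ka}\Bigr)
$$
with the $(K+k)$-fold integral
\begin{align*}
J={}&e^{-ib\sum w_c}\int_{\Gamma_+(R,h)}\frac{d^K\tau}{(2\pi)^K}\,
D(\tau)^{2\ka}\prod_a\Bigl(e^{ib\tau_a}W(v_a)\prod_c(1-y_c/v_a)^{-\ka}\Bigr)\\
&\times\int_{[-\pi,\pi]}\frac{d^k\sigma}{(2\pi)^k}\,D(\sigma)^{2/\ka}
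\prod_l\Bigl(u_l^{-N}W(u_l)^{-1/\ka}\,
\frac{\prod_c(1-y_c/u_l)}{\prod_a(1-v_a/u_l)^2}\Bigr).
\end{align*}
Powers of $W$ are defined by multiplying the $t_r$ by the exponent.

\begin{theorem}\label{duality}
For every $\ka>0$,
\begin{equation}\label{IJ}
I=\frac{(-1)^{Nk}}{S_K(b;\ka)\,S_k(N;1/\ka)}\;J .
\end{equation}
\end{theorem}

We shall deform paths several times, always through paths along which the real
part does not decrease. The factors $D^\gamma$ and $\Delta^\gamma$, with
$\gamma>0$, are then holomorphic while the ordered variables are distinct, and
vanish when two of them meet. By Stokes' theorem, the ordered integral does
not change as long as no singularity of the other factors is crossed.

The same holds for one period of a $2\pi$-periodic path, if the other factors
are symmetric and $2\pi$-periodic. Indeed, the integrand is then invariant
under $(\tau_1,\dots,\tau_K)\mapsto(\tau_2,\dots,\tau_K,\tau_1+2\pi)$, so the
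contributions of the two ends cancel.

\begin{lemma}\label{norm}
For every complex $b$ with $\Re b>0$,
\begin{equation}\label{S}
\int_{\Gamma_+(R,h)}\frac{d^K\tau}{(2\pi)^K}\,D(\tau)^{2\ka}
\prod_a\Bigl(e^{ib\tau_a}\prod_c(1-y_c/v_a)^{-\ka}\Bigr)
=S_K(b;\ka)\,e^{ib\sum w_c}.
\end{equation}
If $b$ is a positive integer, the path may be replaced by $[-\pi,\pi]$.
\end{lemma}

\begin{proof}
Let $b$ be a positive integer, and integrate first over $[-\pi,\pi]$. We use
three facts on the Jack polynomials $P_\mu$ with parameter $1/\ka$
\cite[VI.10]{Mac}. They are orthogonal on the torus for the weight
$|D|^{2\ka}$. For the rectangle $\mu=(b^K)$ one has
$P_\mu(v)=\prod v_a^b$. Finally,
$$
\prod_{a,c}(1-y_c/v_a)^{-\ka}=\sum_\mu b_\mu P_\mu(y)P_\mu(v^{-1}),\qquad
b_{(b^K)}=\prod_{j=1}^K\frac{(\ka j)_b}{(1+\ka(j-1))_b}.
$$
So the ordered integral equals
$\frac{Z_K}{K!}\,b_{(b^K)}\prod y_c^b=S_K(b;\ka)\prod y_c^b$.

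Now move the periodic path to height $h$, and lift its part outside
$|\Re\tau|\le R$ to infinity. The branch cuts are the vertical half-lines
above the $w_c$, and are not met. The integrand is
$O(\prod|v_a|^{b+\ka})$, so we obtain (\ref{S}) for positive integers $b$.

After division by $e^{ib\sum w_c}$, both sides of (\ref{S}) are holomorphic
in $\Re b>0$. For $\Re b\ge1$ they are
$O(e^{C\Re b+2KR|\Im b|})$. If $2KR<\pi$, they agree by Carlson's theorem.
This restriction on $R$ is removed by analytic continuation in the $w_c$.
\end{proof}

Regard $I$ and $J$ as power series in $t_1,t_2,\dots$, where $t_r$ has
{\em weight} $r$. Put $\pl_r=\pl/\pl t_r$ for $r\ge1$, let $\pl_0$ be
multiplication by
$$
P_0=\frac{N+1}2-\frac{k+1}{2\ka},
$$
and define operators which lower the weight by $r$:
\begin{equation}\label{L}
L_r=\ka\sum_{j=0}^r\pl_j\pl_{r-j}+(1-\ka)(r+1)\pl_r
+\sum_{s\ge1}s\,t_s\pl_{s+r},\qquad r\ge1 .
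\end{equation}
For distinct $y_c$, fix a local branch of
$$
\Phi=\prod_cW(y_c)^{-1/2}y_c^{-\alpha/2}\prod_{c<d}(y_c-y_d)^{\ka/2},\qquad
\alpha=\ka(K-N+1)-k-1 .
$$

\begin{lemma}\label{vir}
Both $\Psi=\Phi I$ and $\Psi=\Phi J$ satisfy the Virasoro constraints
\begin{equation}\label{constraints}
L_r\Psi=\sum_c\Bigl(y_c^{r+1}\frac{\pl}{\pl y_c}
+\frac{3\ka-2}4(r+1)y_c^r\Bigr)\Psi,\qquad r\ge1 .
\end{equation}
\end{lemma}

\begin{proof}
For finitely many points $z$ with charges $e_z$, set
$$
\mathcal C=\prod_{\{z,z'\}}(z-z')^{2\ka e_ze_{z'}}\prod_zW(z)^{e_z},\qquad
P_j=\sum_ze_zz^j .
$$
Collect the powers of each variable in $\Phi I$ and $\Phi J$. Up to locally
constant factors, they are integrals of $\mathcal C$, with respect to $d\lb$
and $du\,dv$ respectively, for the following charges:
$$
\begin{array}{c|ccccc}
&\lb_i&v_a&u_l&y_c&0\\ \hline
\Phi I&1&&&-1/2&\alpha/2\ka\\
\Phi J&&1&-1/\ka&-1/2&(\alpha+2b)/2\ka
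\end{array}
$$
Here $\alpha+2b=b+\ka-1$. In both rows the total charge is the number $P_0$
above. Hence $\pl_j\mathcal C=P_j\mathcal C$ for all $j\ge0$ in both cases.
We also have
$$
\sum_{\{z,z'\}}2e_ze_{z'}\frac{z^{r+1}-z'^{\,r+1}}{z-z'}
=\sum_{j=0}^rP_jP_{r-j}-(r+1)\sum_ze_z^2z^r .
$$
With $H(e)=\ka e^2+(1-\ka)e$, it follows that
$$
L_r\mathcal C=\sum_z\bigl(z^{r+1}\pl_z+H(e_z)(r+1)z^r\bigr)\mathcal C .
$$
The origin contributes nothing on the right. Since $H(1)=H(-1/\ka)=1$, each
integration variable contributes $\pl_z(z^{r+1}\mathcal C)$. This integrates
to zero: the integrand is periodic on the circles, and $z^{r+1}\mathcal C$
vanishes when two variables of the same kind meet and when $z=v_a\to0$. The
remaining terms give (\ref{constraints}), as $H(-1/2)=(3\ka-2)/4$.
\end{proof}

\begin{lemma}\label{null}
Let $\ka$ be irrational. A nonzero polynomial in $t$, homogeneous of positive
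weight and annihilated by all $L_r$, $r\ge1$, has weight $Nk$. It is unique up
to a constant factor.
\end{lemma}

\begin{proof}
Put $\pl_{-j}=jt_j/2\ka$ for $j\ge1$. The normally ordered operators
$\ka\sum_{j\in\mathbb Z}:\!\pl_j\pl_{r-j}\!:+(1-\ka)(r+1)\pl_r$,
$r\in\mathbb Z$, extend (\ref{L}). They form the standard Fock representation
of the Virasoro algebra on $\C[t_1,t_2,\dots]$, with central charge
$13-6\ka-6/\ka$ and lowest weight $H(P_0)=h_{N,k}$, where
$$
h_{r,s}=\frac{(\ka r-s)^2-(\ka-1)^2}{4\ka}.
$$
For irrational $\ka$, the Verma module with these parameters has exactly two
composition factors, of lowest weights $h_{N,k}$ and $h_{N,k}+Nk$ (Feigin and
Fuchs \cite{FF}). The Fock module has the same character, hence the same
composition factors. Linearly independent polynomials of weight $d$,
annihilated by all $L_r$ with $r\ge1$, give as many composition factors of
lowest weight $h_{N,k}+d$. The lemma follows.
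\end{proof}

\begin{proof}[Proof of Theorem \ref{duality}]
By continuity we may assume that $\ka$ is irrational and that the $y_c$ are
distinct. It suffices to compare the components $I_d,J_d$ of each weight $d$.
Indeed, these are the Taylor coefficients in $s$ when $W(z)$ is replaced by
$W(sz)$, and both sides are holomorphic for $|s|\le1$.

Expand in negative powers of the $\lb_i$, respectively the $u_l$, and use
rotation invariance. We find $I_d=J_d=0$ for $d<Nk$ and, by Lemma \ref{norm},
\begin{align*}
I_{Nk}&=\E_N\prod_i\lb_i^{-k}W(\lb_i),\\
J_{Nk}&=S_K(b;\ka)\int_{[-\pi,\pi]}\frac{d^k\sigma}{(2\pi)^k}\,
D(\sigma)^{2/\ka}\prod_lu_l^{-N}W(u_l)^{-1/\ka}.
\end{align*}
Neither depends on $y$. The right side of (\ref{constraints}) preserves the
weight, so the lowest component of any solution is annihilated by all $L_r$.
By Lemma \ref{null}, $I_{Nk}$ and $J_{Nk}$ are therefore proportional.

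For $W(z)=(1-sz)^k$, $0<s<1$, we have $I_{Nk}=(-s)^{Nk}$. Lemma \ref{norm},
with $(K,b,\ka)$ replaced by $(k,N,1/\ka)$ and $v=1/u$, gives
$J_{Nk}=S_K(b;\ka)S_k(N;1/\ka)s^{Nk}$. Thus the two sides of (\ref{IJ}) agree
in all weights $\le Nk$. Their difference, multiplied by $\Phi$, solves
(\ref{constraints}). If it were nonzero, its lowest component would contradict
Lemma \ref{null}.
\end{proof}

\section{Proof of Theorem 1.1}

Let $\ka=p/q$, and introduce
$$
\xi(z)=\prod_{i=1}^N2\sin\frac{\theta_i-z/N}2,\qquad
g(w)=|w|^{\beta}\,(w/\bar w)^p,\quad g(0)=0,
$$
\begin{equation}
G_{N,\ep}(x)=A^nN^{-\ka n^2}\,\E_N\prod_{j=1}^ng\bigl(\xi(x_j-i\ep)\bigr),
\qquad\ep\ge0 .
\end{equation}
On the real axis $\xi$ is real, so $g(\xi)=|\xi|^\beta$ there. Take the
circular ensemble with $N+n$ points and multiply its angles by $N$. By
(\ref{circ}) and Stirling's formula, its $n$-point function is
\begin{align}
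\rho_n^{(N)}(x)&=\frac{(N+n)!}{N!\,(2\pi N)^n}\frac{Z_N}{Z_{N+n}}
\prod_{i<j}\Bigl|2\sin\frac{x_i-x_j}{2N}\Bigr|^\beta\,
\E_N\prod_j|\xi(x_j)|^\beta\nonumber\\
&=(1+o(1))\prod_{i<j}|x_i-x_j|^\beta\;G_{N,0}(x),\label{rhoN}
\end{align}
locally uniformly in $x$.

\begin{lemma}\label{limit}
For fixed $\ep>0$, $G_{N,\ep}\to G_\ep$ locally uniformly as $N\to\infty$.
\end{lemma}

\begin{proof}
Apply Theorem \ref{duality} with $k=np$ and $K=n(q-1)$, so that $b=\ka(N+n)$.
Let the $w_c$ be the points $(x_j+i\ep)/N$, each repeated $q-1$ times, and let
$$
W(z)=\prod_j\bigl(1-ze^{-i(x_j-i\ep)/N}\bigr)^{\ka+p}.
$$
Set
$$
X_j=\prod_i\bigl(1-\lb_ie^{-i(x_j-i\ep)/N}\bigr)
=(-i)^Ne^{\frac i2\sum\theta_i}\,e^{-\frac i2(x_j-i\ep)}\,\xi(x_j-i\ep).
$$
By (\ref{key}), the factors $1-e^{i(x_j+i\ep)/N}/\lb_i$ occur in $I$ with the
exponent $\ka-p$. They are the conjugates of the factors of $X_j$. Hence
$$
I=\E_N\prod_j\Bigl(g(X_j)\prod_i\lb_i^{-p}\Bigr)
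=(-1)^{Nk}e^{-n\ka\ep-ip\sum x_j}\,\E_N\prod_jg\bigl(\xi(x_j-i\ep)\bigr),
$$
and (\ref{IJ}) becomes
\begin{equation}\label{GJ}
G_{N,\ep}(x)=\frac{A^nN^{-\ka n^2}e^{n\ka\ep+ip\sum x_j}}
{S_K(b;\ka)\,S_k(N;1/\ka)}\;J .
\end{equation}

In $J$, take $N^{-1}\Gamma_+$ as the $\tau$-path. Apart from
$D(\sigma)^{2/\ka}$, the $\sigma$-integrand is meromorphic. Its only poles in
the closed lower half-plane are at $(x_j-i\ep)/N$, modulo $2\pi$. The whole
integrand is $O(\prod|u_l|^{C-N})$ there, away from these poles, with $C$
independent of $N$. For large $N$ we may therefore deform the $\sigma$-path
into $N^{-1}\Gamma_-$.

Now replace $\sigma,\tau$ by $\sigma/N,\tau/N$. We have
$N(1-e^{i\zeta/N})\to-i\zeta$ and $2N\sin(\zeta/2N)\to\zeta$. For
$|\Re\zeta|\le2R$ and large $N$, both expressions have modulus between
$C^{-1}|\zeta|e^{-|\Im\zeta|/N}$ and $C|\zeta|e^{|\Im\zeta|/N}$. After the
powers of $N$ are extracted, the integrand thus converges to that of
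(\ref{G}), and is dominated by
$C\exp(-\frac\ka2\sum\Im\tau_a-\frac12\sum|\Im\sigma_l|)$. The extracted
exponent of $N$ is
$$
-K-\ka K(K-1)-2\ka nK-k-\frac{k(k-1)}\ka+2nk+2kK .
$$
Since $k-\ka K=\ka n$, this equals $\ka n^2+K(\ka-1)+k(1/\ka-1)$. On the other
hand,
$$
(2\pi)^KS_K(b;\ka)\sim A^{-K}N^{K(\ka-1)},\qquad
(2\pi)^kS_k(N;1/\ka)\sim B^{-k}N^{k(1/\ka-1)},
$$
$$
e^{-ib\sum w_c}\to e^{(p-\ka)(n\ep-i\sum x_j)} .
$$
All powers of $N$ in (\ref{GJ}) cancel, and the limit is (\ref{G}).
\end{proof}

\begin{lemma}\label{holder}
Uniformly in $N$, in $x\in\R^n$ and in $0\le\ep\le\frac12$,
$$
|G_{N,\ep}(x)|\le C,\qquad|G_{N,\ep}(x)-G_{N,0}(x)|\le C\ep^\eta .
$$
\end{lemma}

\begin{proof}
Morris' integral \cite[Ch.~4]{Fo2} gives
$$
\E_N\prod_i|1-\lb_i|^{\beta n}
=\prod_{j=0}^{N-1}\frac{\Gamma(1+\ka j)\,\Gamma(1+\ka j+2\ka n)}
{\Gamma(1+\ka j+\ka n)^2}\le CN^{\ka n^2}.
$$
The function $\zeta\mapsto\E_N\prod|1-\lb_i\zeta|^{\beta n}$ is radial and
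subharmonic, so it obeys the same bound for $|\zeta|\le1$. Together with
$|\xi(\bar z)|=|\xi(z)|$, this gives $\E_N|\xi(z)|^{\beta n}\le CN^{\ka n^2}$
for $|\Im z|\le2$. Let $M$ be the maximum of $|\xi|$ on the $n$ discs
$|z-x_j|\le1$. The sub-mean value inequality for $|\xi|^{\beta n}$ yields
$\E_NM^{\beta n}\le CN^{\ka n^2}$, which proves the first bound.

Cauchy's estimate gives $|\xi(x_j-i\ep)-\xi(x_j)|\le C\ep M$. The function $g$
is homogeneous of degree $\beta$ and smooth away from $0$. Hence
$|g(w)-g(w')|\le CM^{\beta-\eta}|w-w'|^\eta$ for $|w|,|w'|\le M$. The products
defining $G_{N,\ep}$ and $G_{N,0}$ thus differ by at most
$C\ep^\eta M^{\beta n}$, which proves the second bound.
\end{proof}

By the two lemmas, $G_{N,0}$ converges locally uniformly to a function $G_0$,
and $|G_\ep-G_0|\le C\ep^\eta$. By (\ref{rhoN}), $\rho_n^{(N)}$ converges
locally uniformly to the right side of (\ref{formula}). This holds for every
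$n$, so the number of rescaled points in a bounded interval has bounded
moments of all orders. Convergence in law of the point processes then implies
convergence of their factorial moment measures. The limit of $\rho_n^{(N)}$ is
therefore the $n$-point function of Sine$_\beta$.\qed

\section{Proof of Theorem 1.2}

In this section $\E_N$ refers to the Gaussian ensemble (\ref{gauss}). For
distinct non-real $w_1,\dots,w_M$ and exponents $\alpha_a\in\{1,-\ka\}$, let
$$
F(w)=\E_N\prod_{a=1}^M\prod_{i=1}^N(w_a-\lb_i)^{\alpha_a}.
$$

\begin{lemma}
For each $a$,
\begin{equation}\label{bpz}
\frac{\ka}{\alpha_a^2}\frac{\pl^2F}{\pl w_a^2}
-\frac{\ka w_a}{\alpha_a}\frac{\pl F}{\pl w_a}+\ka NF
+\sum_{c\ne a}\frac1{w_a-w_c}\Bigl(\frac{\alpha_c}{\alpha_a}
\frac{\pl F}{\pl w_a}-\frac{\pl F}{\pl w_c}\Bigr)=0 .
\end{equation}
\end{lemma}

\begin{proof}
Let $\phi$ be the full integrand of $F$, and put
$U_a=\sum_i(w_a-\lb_i)^{-1}$ and $T_a=\sum_i(w_a-\lb_i)^{-2}$. The divergence
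$\sum_i\pl_{\lb_i}\bigl(\phi/(w_a-\lb_i)\bigr)$ has integral zero, and equals
$$
\Bigl(\ka U_a^2+(1-\ka-\alpha_a)T_a-\ka(w_aU_a-N)
+\sum_{c\ne a}\alpha_c\frac{U_a-U_c}{w_a-w_c}\Bigr)\phi .
$$
Now $\pl_{w_a}\phi=\alpha_aU_a\phi$ and
$\pl_{w_a}^2\phi=(\alpha_a^2U_a^2-\alpha_aT_a)\phi$. Both admissible exponents
satisfy $1-\ka-\alpha_a=-\ka/\alpha_a$, and (\ref{bpz}) follows.
\end{proof}

Consider the $2^M$ derivatives of $F$ in which no variable is repeated. By
(\ref{bpz}) and induction on the order, every derivative of $F$ is a linear
combination of these. The coefficients are polynomials in $N$, the $w_a$ and
the $(w_a-w_c)^{-1}$.

Take $M=2n(p+q-1)$, and let the $w_a$ be the points $x_j\pm il\ep$, with
$1\le l\le p+q-1$. Give them the exponent $1$ if $l\le p$, and $-\ka$
otherwise. For distinct real $x_j$, put
$$
r_{N,\ep}(x)=\prod_{i<j}|x_i-x_j|^\beta\,e^{-\ka\sum x_j^2/2}\,F(w).
$$
The quantities $|x_j+il\ep-\lb|$ are all comparable to $|x_j-\lb|+\ep$, and
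their exponents add up to $2p-2(q-1)\ka=\beta$. By dominated convergence,
$F(w)\to\E_N\prod_{i,j}|x_j-\lb_i|^\beta$ as $\ep\to0$, locally boundedly. So
$r_{N,\ep}$ tends to a positive multiple $r_N$ of the $n$-point function of
the Gaussian ensemble with $N+n$ points.

The $2^M+1$ functions $\pl_{x_j}^sr_{N,\ep}$, $0\le s\le2^M$, are combinations
of $2^M$ functions, with coefficients in the field $\C(N,\ep,x)$. Their
coefficient vectors are linearly dependent. After clearing denominators, we
get a nonzero operator
$$
\mathcal D=\sum_{s\le2^M}a_s(N,\ep,x)\,\pl_{x_j}^s,\qquad a_s\in\C[N,\ep,x],
$$
which annihilates $r_{N,\ep}$ for all $N$ and all $\ep>0$. Dividing by a power
of $\ep$, we may assume $\mathcal D_0:=\mathcal D|_{\ep=0}\ne0$. Then
$\mathcal D_0r_N=0$ in the sense of distributions.

We now scale the equation, as in \cite{AvM}. Substitute
$$
N=\nu^6,\quad x_i=2\nu^3+s_i/\nu\quad\mbox{(edge)},\qquad
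N=\nu^2,\quad x_i=s_i/2\nu\quad\mbox{(bulk)}.
$$
In each case $\mathcal D_0$ becomes a nonzero Laurent polynomial in $\nu$,
whose coefficients are operators in $\pl/\pl s_j$ with polynomial coefficients
in $s$. Its leading coefficient annihilates the weak limit of the rescaled
$n$-point functions.

It remains to see that this limit is $\rho_n$. Let $m_N$ be the Stieltjes
transform of the empirical measure of the $\lb_i/\sqrt N$, and $m$ that of the
semicircle law. Bourgade, Mody and Pain \cite[Theorem 1.1]{BMP} prove that,
for every $\beta>0$ and every fixed $l$,
$$
\E_N|m_N(E+iy)-m(E+iy)|^l=O\bigl((Ny)^{-l}\bigr),\qquad
|E|\le2,\quad N^{-1}\le y\le y_0 .
$$
At most $2Ny\,|\Im m_N(E+iy)|$ of the points lie within distance $y$ of $E$.
Take $E=2$, $y=CN^{-2/3}$, or $E=0$, $y=C/N$. In both cases
$Ny\,|\Im m(E+iy)|$ is bounded. So the number of rescaled points in a bounded
interval has bounded moments of all orders. The convergence in law of
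\cite{RRV,VV} then implies convergence of the factorial moment measures.\qed

\section{Proof of Theorem 1.3}

\noindent{\bf (i)} {\em Separation into clusters.} In $G_\ep(Lx)$, push the
horizontal parts of the paths between the points $Lx_j$ to $\pm i\infty$. Then
$\Gamma_\pm$ becomes the succession of the loops $Lx_j+\Gamma_\pm(1,\ep/2)$.
The integral becomes a finite sum of terms, in which the $j$-th loops carry
$k_j$ of the $\sigma$'s and $l_j$ of the $\tau$'s.

We claim that a term vanishes if some $l=l_j$ is at least $q$. After a shift,
the integral over these $l$ variables is the value at $\gamma=\ka$ of
\begin{equation}\label{loop}
\int_{\Gamma_+(1,\ep/2)}\Delta(\tau)^{2\gamma}
\prod_{a=1}^l(\ep+i\tau_a)^{-\gamma(q-1)}\,Q(\tau)\,d^l\tau .
\end{equation}
Here $Q$ is symmetric, holomorphic inside the loop and exponentially decaying.
With $Q$ held fixed, (\ref{loop}) is holomorphic in $\Re\gamma>0$.

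For small $\gamma>0$, collapse the loop onto the half-line above $i\ep$. Fix
the heights of the variables, and sum over the side on which each one lies. A
variable with $s$ others below it contributes the phase
$-ie^{i\pi\gamma(q-1-s)}$ on the left side, and $ie^{-i\pi\gamma(q-1-s)}$ on
the right side. The sum is
$$
\prod_{s=0}^{l-1}2\sin\pi\gamma(q-1-s),
$$
which is zero for $l\ge q$. So (\ref{loop}) vanishes for all $\gamma$, as
claimed. Since $\sum l_j=n(q-1)$, only the terms with all $l_j=q-1$ remain.

\medskip
\noindent{\bf (ii)} {\em Expansion for positive $\ep$.} In such a term put
$m_j=p-k_j$, so that $m_j\le p$ and $\sum m_j=0$. Shift the variables of the
$j$-th cluster by $Lx_j$. The exponentials produce $e^{iL\sum m_jx_j}$.

Each factor linking two clusters $i<j$ is, up to a constant, a power of
$$
L(x_j-x_i)\Bigl(1+\frac{\zeta}{L(x_j-x_i)}\Bigr),
$$
where $\zeta$ is linear in the shifted variables and $\ep$, and
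$|\Re\zeta|\le2$. Together with the factor $|Lx_j-Lx_i|^\beta$ of
(\ref{formula}), the exponents add up to
$$
2\ka\Bigl(q-\frac{k_i}\ka\Bigr)\Bigl(q-\frac{k_j}\ka\Bigr)=\frac{2m_im_j}\ka .
$$
The total power of $L$ is therefore $-\sum m_j^2/\ka$.

For large $L$ the brackets containing $\zeta$ have real part at least $1/2$.
Expand their product in $1/L$. The remainder of order $s$ is at most $L^{-s}$
times a polynomial in the moduli of the variables. The factors within the
clusters are bounded by a fixed negative power of $\ep$ times an exponentially
decaying function.

Enumerate the distinct functions of $L$ occurring in (\ref{expansion}) as
$e_\mu(L)=e^{i\omega_\mu L}L^{-s_\mu}$. With the error bound of Theorem
\ref{main}, we obtain for every $s>0$
\begin{equation}\label{twoerrors}
\rho_n(Lx)=\sum_{s_\mu<s}c_\mu(\ep)\,e_\mu(L)
+O(\ep^{-a}L^{-s})+O(\ep^\eta L^a),
\end{equation}
uniformly for $0<\ep\le\frac12$ and large $L$. The exponent $a$ and the
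coefficients $c_\mu(\ep)$ do not depend on $s$.

\medskip
\noindent{\bf (iii)} {\em Removal of $\ep$.} Given $S>0$, put $M=(S+a)/\eta$
and $s=S+aM$. For
$$
T\le L\le2T,\qquad\tfrac12T^{-M}\le\ep\le T^{-M},
$$
both errors in (\ref{twoerrors}) are $O(T^{-S})$. Consider the finitely many
functions $y\mapsto e^{i\omega_\mu Ty}y^{-s_\mu}$, $s_\mu<s$, in $L^2[1,2]$.
By the Riemann--Lebesgue lemma, their Gram matrix tends to a positive definite
matrix as $T\to\infty$. Subtracting (\ref{twoerrors}) for two values
$\ep,\ep'$ in the above range therefore gives
$$
c_\mu(\ep)-c_\mu(\ep')=O(T^{s_\mu-S})=O\bigl(\ep^{(S-s_\mu)/M}\bigr).
$$
For fixed $\mu$, the last exponent exceeds $\eta/2$ once $S$ is large.
Summing over dyadic values of $\ep$, we find a constant $c_\mu$ with
$c_\mu(\ep)=c_\mu+O(\ep^{\eta/2})$.

Finally, insert this in (\ref{twoerrors}) with $\ep=L^{-M}$. Since
$|e_\mu(L)|\le1$ and $M\eta\ge S$,
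$$
\rho_n(Lx)=\sum_{s_\mu<s}c_\mu e_\mu(L)+O(L^{-S/2}).
$$
As $S$ is arbitrary, this proves (\ref{expansion}).\qed

\section{Appendix: two checks of the formula}

For $n=1$, formula (\ref{formula}) must give the density $1/2\pi$. We take
$x=0$.

If $\beta=2$, then $A=B=1/2\pi$, and (\ref{G}) is a single residue:
$$
G_\ep=\frac{e^\ep}{(2\pi)^2}\int_{\Gamma_-}
\frac{e^{-i\sigma}d\sigma}{(\ep-i\sigma)^2}=\frac1{2\pi}.
$$

If $\beta=1$, then $p=1$, $q=2$ and $A^2B=1/16\pi^2$. Take the residue in
$\sigma$, and collapse $\Gamma_+$ onto its cut. With $\delta=2\ep$ and
$$
Y_a=\int_0^\infty r^{-1/2}(r+\delta)^{-a}e^{-r/2}\,dr,
$$
one finds
$$
G_\ep=\frac{e^{-\ep/2}}{8\pi}
\Bigl((\delta-2)Y_{1/2}+4(\delta-1)Y_{3/2}+6\delta Y_{5/2}\Bigr).
$$
As $\delta\to0$, we have $\delta Y_{1/2}\to0$, $4\delta Y_{3/2}\to8$, and
$$
2Y_{1/2}+4Y_{3/2}=\frac8\delta+2+o(1),\qquad
6\delta Y_{5/2}=\frac8\delta-2+o(1).
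$$
The divergent terms cancel and the bracket tends to $4$, so $G_0=1/2\pi$. This
example also shows that the limit in (\ref{formula}) cannot be taken under the
integral sign.

\end{document}
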